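\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\renewcommand{\mathcal}{\mathscr}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\X}{\mathcal X}
\newcommand{\tc}{\tilde\chi}
\newcommand{\eps}{\varepsilon}
\newcommand{\PV}{\mathrm{P.V.}\!}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Analyticity of nonlocal minimal surfaces]{Analyticity for integro-differential equations\\ and nonlocal minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $s$-minimal surfaces are real analytic at all their regular points, whatever the exterior data. If such a surface is locally the graph of a continuous function $u$, then $u$ is analytic near a point if and only if an explicit integral diverges. This is always so for $u\in C^{0,1/(2+s)}$, and can fail for $u\in C^{0,1/3}$. Lipschitz graphs satisfy Cauchy estimates that are uniform in $s\in(0,1)$. The main tool is an analyticity theorem for a class of nonlinear integro-differential equations.
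\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Nonlocal minimal surfaces were introduced by Caffarelli, Roquejoffre and Savin \cite{CRS} as a model for interfaces with long range interactions. Let $n\ge2$, $s\in(0,1)$, and
$$k(Z):=|Z|^{-n-s},\qquad I(A,B):=\int_A\int_B k(X-Y)\,dY\,dX .$$
The boundary of a measurable set $E\subset\R^n$ is an \emph{$s$-minimal surface} in $\Omega$ if $E$ minimizes $I(E\cap\Omega,E^c)+I(E\setminus\Omega,\Omega\setminus E)$ among the sets that agree with it outside $\Omega$. With $\tc_E:=\chi_E-\chi_{E^c}$, the nonlocal mean curvature is
$$H[E](X):=\lim_{\eps\to0}H_\eps[E](X),\qquad H_\eps[E](X):=\int_{|Z|>\eps}\tc_E(X+Z)\,k(Z)\,dZ.$$
We call $E$ a \emph{viscosity solution} in $\Omega$ if $H[E]\le0$ at the points of $\partial E\cap\Omega$ with an interior tangent ball, and $H[E]\ge0$ at those with an exterior tangent ball. Minimizers are viscosity solutions \cite[Theorem 5.1]{CRS}.

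Flat $s$-minimal surfaces are of class $C^{1,\alpha}$ by \cite{CRS}. Barrios, Figalli and Valdinoci \cite{BFV} proved that they are then $C^\infty$, and Figalli and Valdinoci \cite{FV} showed that Lipschitz regularity suffices for this conclusion (see Fall \cite{Fa} for weak solutions). Cabr\'e and Cozzi \cite{CC} obtained a gradient estimate, hence smoothness, for sets that are subgraphs in the whole of $\R^n$. Whether $s$-minimal surfaces are analytic is stated as an open problem in \cite{DV}, and to our knowledge it has remained so.

We answer this question, and we find the exact condition on a local graph under which the conclusion holds.\footnote{Throughout, $d:=n-1$, and points of $\R^n$ or $\C^n$ are written $X=(x,x_n)$, $Y=(y,y_n)$, $Z=(z,z_n)$. Balls in $\R^n$ are denoted by $B_r(X)$ and balls in $\R^d$ by $B'_r(x)$, the center being omitted when it is $0$. Given $u$, we set $\Gamma(x):=(x,u(x))$.} Nothing is assumed on $E$ outside $B_R$.

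\begin{theorem}\label{main}
Let $s\in(0,1)$, and let $E$ be a viscosity solution in $B_R$ (for instance, let $\partial E$ be $s$-minimal in $B_R$). Assume that
\begin{equation}\label{graph}
E\cap B_R=\{x_n<u(x)\}\cap B_R,\qquad u\in C(B'_R),\qquad u(0)=0.
\end{equation}
Then $u$ is real analytic near $0$ if and only if
\begin{equation}\label{crit}
\int_{B'_R}\frac{dy}{\big(|y|^2+u(y)^2\big)^{(n+s)/2}}=+\infty .
\end{equation}
Moreover, \eqref{crit} holds whenever $u$ is of class $C^{0,1/(2+s)}$ near $0$.
\end{theorem}

Applied at each point of the graph, this improves both sides of \cite[Theorem~1]{BFV}: the hypothesis $C^{1,\alpha}$ becomes $C^{0,1/(2+s)}$, and the conclusion $C^\infty$ becomes analyticity. The proof also covers prescribed curvature. Together with the partial regularity theory of \cite{CRS,SV,CV,BFV}, it gives the following.

\begin{corollary}\label{cor}
{\rm(i)} If $\partial E$ is a $C^\infty$ hypersurface in an open set $\Omega$ and $H[E]=h$ on $\partial E\cap\Omega$, with $h$ real analytic in $\Omega$, then $\partial E\cap\Omega$ is real analytic.

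{\rm(ii)} An $s$-minimal surface in $\Omega$ is a real analytic hypersurface outside a relatively closed set of Hausdorff dimension at most $n-3$. This set is empty if $n=2$, and also if $n\le7$ and $s$ is close to $1$.
\end{corollary}

In particular, two smooth $s$-minimal surfaces with a contact of infinite order coincide near the contact point, even if their exterior data differ. The exceptional set in (ii) cannot be removed in general, in view of the singular minimizing cones of \cite{Pal,dPW}.

For Lipschitz graphs the radius of analyticity does not degenerate at either end of the range of $s$.

\begin{theorem}\label{cauchy}
Let $E$ be a viscosity solution in $B_R$ satisfying \eqref{graph}, with $u$ Lipschitz of constant $L$. There is $C$, depending only on $n$ and $L$ and not on $s\in(0,1)$, such that
$$|\partial^\alpha u|\le C^{|\alpha|}\,|\alpha|!\,R^{1-|\alpha|}\quad\text{in }B'_{R/C},\qquad\text{for all }|\alpha|\ge1 .$$
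\end{theorem}

Condition \eqref{crit} is not automatic, even for minimizers.

\begin{theorem}\label{sharp}
{\rm(i)} For every $n\ge2$ and $s\in(0,1)$ there is an $s$-minimal surface in a ball $B_R$ which satisfies \eqref{graph} with $u\in C^{0,1/3}(B_R')$, and $u$ is not Lipschitz near $0$.

{\rm(ii)} Suppose that all nontrivial $s$-minimal cones in $\R^{n-1}$ are half-spaces. Then any $s$-minimal surface in $B_R$ satisfying \eqref{graph} is an analytic hypersurface near $0$. If in addition $u(x)=o(|x|^{1/3})$ as $x\to0$, then $u$ is analytic near $0$.
\end{theorem}

The assumption in (ii) holds for $n\le3$ by \cite{SV}, and for $n\le8$ and $s$ close to $1$ by \cite{CV}. In these cases the critical H\"older exponent for minimizers is exactly $1/3$. In general it lies in $[1/3,1/(2+s)]$, and we do not determine it.

The step from smoothness to analyticity comes from a general result. Let $d\ge1$, $\sigma\in(1,2)$, $L\ge1$, $\Lambda\ge4$, and
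\begin{align*}
\mathcal U&:=\{X\in\C^n:\ |X|<1/\Lambda\},\\
\mathcal C&:=\{Z+W:\ Z\in\R^n,\ |z_n|\le L|z|,\ W\in\C^n,\ |W|<|z|/\Lambda\}.
\end{align*}
We consider a holomorphic function $\K$ on $\mathcal U\times\mathcal C$ such that
\begin{equation}\label{K1}
\K(X,-Z)=-\K(X,Z),\qquad |\K(X,Z)|\le(2-\sigma)\Lambda\,|Z|^{1-d-\sigma}.
\end{equation}
We assume that it is elliptic: for real $Z$ with $|z_n|\le L|z|$ and $0<|z|<1/\Lambda$,
\begin{equation}\label{K2}
\operatorname{Re}\partial_{z_n}\K(0,Z)\ge(2-\sigma)\Lambda^{-1}|z|^{-d-\sigma}.
\end{equation}

\begin{theorem}\label{general}
Let $\K$ be as above, and let $f$ be holomorphic in $\mathcal U$ with $|f-f(0)|\le\Lambda$. Let $u\in C^\infty(B'_1)$ be real valued, with
\begin{equation}\label{ub}
u(0)=0,\qquad|\nabla u|\le L,\qquad |D^ju|\le\Lambda\quad\text{for }2\le j\le d+3,
\end{equation}
and assume that, whenever $\Gamma(x)\in\mathcal U$,
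\begin{equation}\label{eq}
\PV\int_{B'_1}\K\big(\Gamma(x),\Gamma(y)-\Gamma(x)\big)\,dy=f(\Gamma(x)).
\end{equation}
Then there is $C$, depending only on $d$, $L$ and $\Lambda$, such that
\begin{equation}\label{an}
|\partial^\alpha u|\le C^{|\alpha|}\,|\alpha|!\quad\text{in }B'_{1/C},\qquad\text{for all }|\alpha|\ge1 .
\end{equation}
\end{theorem}

Writing $\delta u(x,w):=u(x+w)+u(x-w)-2u(x)$, we obtain an analytic counterpart of the bootstrap theorem \cite[Theorem 5]{BFV}.

\begin{corollary}\label{linear}
Let $\sigma\in(1,2)$, and let $u\in L^\infty(\R^d)\cap C^\infty(B'_1)$ solve
$$\int_{\R^d}K(x,w)\,\delta u(x,w)\,dw=f(x,u(x))\quad\text{in }B_1',$$
with $f$ real analytic. Assume that, for some $A>0$ and all $x\in B'_1$, we have $K(x,w)\ge A^{-1}|w|^{-d-\sigma}$ for $0<|w|<1/A$, and
$$|\partial_x^\mu\partial_w^\nu K(x,w)|\le A^{1+|\mu|+|\nu|}\,\mu!\,\nu!\,|w|^{-d-\sigma-|\nu|}\quad\text{for all $w\neq0$ and all }\mu,\nu.$$
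Then $u$ is real analytic in $B'_1$.
\end{corollary}

For such equations, Gevrey regularity was proved in \cite{AFV}, and analyticity was proved by Blatt \cite{Bl} for a class of kernels independent of $x$. These results do not reach the equation $H[E]=0$, whose kernel depends on the solution.

Several ideas below are borrowed. Theorem~\ref{general} uses the parameter trick of \cite{An}, with the localized translations of \cite{EPS}; it leads to the quantities estimated in Kato's method \cite{Kat}. Since the translated solutions are known in advance, we need only a lower bound for the linearized operator, and never solve a Dirichlet problem. This lets us work in the Wiener algebra, where the bound is elementary. The Lipschitz estimate behind \eqref{crit} combines the sliding of perturbed translates from \cite{FV} with the sup-convolutions of variable radius of Caffarelli \cite{Caf}. It may be seen as a viscosity version of the strong maximum principle for the vertical component of the normal, the function studied in \cite{CC}.

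Section~\ref{s:gen} contains the proofs of Theorem~\ref{general} and Corollary~\ref{linear}, and Section~\ref{s:main} those of Theorem~\ref{main} and Corollary~\ref{cor}. Theorems~\ref{cauchy} and~\ref{sharp} are proved in Sections~\ref{s:cauchy} and~\ref{s:sharp}.

\section{Proof of Theorem~\ref{general}}\label{s:gen}

In this section $c$ and $C$ depend only on $d,L,\Lambda$, and subscripts indicate further dependence. No constant depends on $\sigma$.

\subsection{Toolbox}

\subsubsection{The Wiener algebra}
Let $\A$ be the space of functions $g(x)=\int e^{ix\cdot\xi}\,d\mu_g(\xi)$, with $\mu_g$ a finite complex measure on $\R^d$. For $\theta\ge0$ set
$$\|g\|:=|\mu_g|(\R^d),\qquad [g]_\theta:=\int|\xi|^\theta\,d|\mu_g|,\qquad\|g\|_\theta:=\int(1+|\xi|)^\theta\,d|\mu_g| .$$
For vector valued functions we add the norms of the components. Each space $\A^\theta:=\{\|g\|_\theta<\infty\}$ is a Banach algebra with unit, on which translations act continuously and isometrically, and $\sup|g|\le\|g\|$.

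\begin{lemma}\label{wiener}
{\rm(a)} We have $\|g(\cdot+w)-g\|\le|w|\,[g]_1$ and
$$(2-\sigma)\int_{\R^d}\|\delta g(\cdot,w)\|\,|w|^{-d-\sigma}\,dw\le C[g]_\sigma .$$

{\rm(b)} We have $[g(\cdot/r)]_\theta=r^{-\theta}[g]_\theta$. If $g\in C_c^\infty(B'_2)$ and $\theta\in[0,2]$, then $[g]_\theta\le C\|g\|_{C^{d+3}}$.

{\rm(c)} If $g\in\A^\sigma$ vanishes outside $B'_{\rho}$, then $\|g\|\le C\rho^\sigma[g]_\sigma$ and $[g]_1\le C\rho^{\sigma-1}[g]_\sigma$.

{\rm(d)} If $F$ is holomorphic and $|F|\le M$ in the polydisc $\{|\zeta_i|<r_i\}\subset\C^N$, then $(g_1,\dots,g_N)\mapsto F(g_1,\dots,g_N)$ is a holomorphic map from $\{\|g_i\|_\theta<r_i/2\}$ to $\A^\theta$, bounded by $2^NM$.
\end{lemma}

\begin{proof}
We have $\|\delta g(\cdot,w)\|=\int2(1-\cos w\cdot\xi)\,d|\mu_g|$ and $|e^{iw\cdot\xi}-1|\le|w||\xi|$. So (a) follows from Fubini's theorem and $2(1-\cos t)\le\min\{4,t^2\}$. Part (b) follows from scaling and from $|\hat g(\xi)|\le C\|g\|_{C^{d+3}}(1+|\xi|)^{-d-3}$.

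In (c) we may take $\rho=1$. Then $\mu_g$ has a density bounded by $C\sup|g|\le C\|g\|$, so $\|g\|\le C\eps^d\|g\|+\eps^{-\sigma}[g]_\sigma$ for every $\eps>0$. We choose $\eps$ small and use $[g]_1\le\|g\|+[g]_\sigma$.

For (d), insert the $g_i$ in the Taylor series of $F$, whose coefficients are bounded by $M\prod r_i^{-\alpha_i}$.
\end{proof}

\subsubsection{Smooth curves in the zero set of a holomorphic map}
The next lemma is the classical method of majorants. The derivative is not required to be onto.

\begin{lemma}\label{major}
Let $\X$, $\mathcal Y$ be complex Banach spaces and $M\ge1$. Let $\G$ be a holomorphic map from $\{(t,v)\in\C\times\X:|t|+\|v\|<1/M\}$ to $\mathcal Y$, bounded by $M$, with $\|v\|\le M\|\partial_v\G(0,0)v\|$ for all $v\in\X$. Let $t\mapsto v_t\in\X$ be a $C^\infty$ curve, defined for real $t$ near $0$, with $v_0=0$ and $\G(t,v_t)=0$. Then $\|\partial_t^jv_t|_{t=0}\|\le C_M^j\,j!$ for all $j\ge1$.
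\end{lemma}

\begin{proof}
By Cauchy's estimates and polarization, the Taylor series of $\G$ at the origin is given by symmetric $i$-linear maps $G_i$ of norm at most $M(3M)^i$. Let $p_j$ be the Taylor coefficients of $t\mapsto(t,v_t)$ at $0$. Differentiating $\G(t,v_t)=0$ gives
$$G_1p_j=-\sum_{i\ge2}\ \sum_{j_1+\dots+j_i=j}G_i(p_{j_1},\dots,p_{j_i}),$$
where all $j_l\ge1$. For $j=1$ we get $\|p_1\|\le a:=1+3M^3$. For $j\ge2$ the first component of $p_j$ vanishes, so $\|p_j\|\le M\|G_1p_j\|$. Hence $S_N:=\sum_{j\le N}\|p_j\|\tau^j$ satisfies
$$S_{N+1}\le a\tau+M^2\sum_{i\ge2}(3MS_N)^i .$$
With $\tau:=1/(72M^4a)$, induction gives $S_N\le2a\tau$ for all $N$.
\end{proof}

\subsection{Localization}
Fix $\phi\in C_c^\infty(B'_2)$ with $0\le\phi\le1$ and $\phi=1$ in $B'_1$, and let $\phi_r:=\phi(\cdot/r)$. Set
$$\ell(x):=\nabla u(0)\cdot x,\qquad Z_w:=(w,\ell(w)),\qquad c_0:=1/(4n\Lambda).$$
By \eqref{K1}, Cauchy's estimates and Lemma~\ref{wiener}(d), if $Q,V\in\A^n$ are vectors of $n$ elements of $\A$ with $\|Q\|<c_0$ and $\|V\|<c_0|w|$, then
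\begin{equation}\label{KA}
\big\|\partial_X^\mu\partial_Z^\nu\K(Q,Z_w+V)\big\|\le C(2-\sigma)|w|^{1-d-\sigma-|\nu|}\qquad\text{for }|\mu|+|\nu|\le2 .
\end{equation}

Let $r>0$ be small, to be fixed later, and define
$$b:=\phi_r\,(u-\ell),\qquad\tilde\Gamma(x):=Z_x+b(x)e_n,\qquad Q_0:=\phi_{2r^2}\,\Gamma .$$
Then $\tilde\Gamma=\Gamma$ in $B'_r$. By \eqref{ub} and Lemma~\ref{wiener}(b),
\begin{equation}\label{small}
[b]_\theta\le Cr^{2-\theta}\quad(0\le\theta\le2),\qquad\|Q_0\|\le Cr^2 .
\end{equation}

For $X\in\C^n$ with $|X|<c_0r$, put
$$\tilde f(X):=f(X)-\int_{B'_1\setminus B'_r}\K(X,\Gamma(y)-X)\,dy+\int_{\R^d\setminus B'_r}\K(X,\tilde\Gamma(y)-X)\,dy .$$
Both $\Gamma(y)$ and $\tilde\Gamma(y)$ lie in the cone $\{|z_n|\le L|z|\}$, so $\tilde f$ is holomorphic.

We claim that $|\tilde f|\le C_r$. First, \eqref{eq} at $x=0$ gives $|f(0)|\le C$, since $\K(0,\Gamma(y))$ differs from the odd function $\K(0,Z_y)$ by at most $C(2-\sigma)|y|^{2-d-\sigma}$. Next, for $|y|>1$ the last integrand differs from the odd function $\K(X,Z_y)$ by at most $C|y|^{-d-\sigma}$. The remaining integrals are clearly bounded by $C_r$.

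For $r$ small, equation \eqref{eq} now reads
\begin{equation}\label{eq2}
\PV\int_{\R^d}\K\big(\tilde\Gamma(x),\tilde\Gamma(y)-\tilde\Gamma(x)\big)\,dy=\tilde f(\tilde\Gamma(x))\qquad\text{for }x\in B'_{2r^2}.
\end{equation}

\subsection{The equation along a family of diffeomorphisms}
Let $0<\rho\le r^2/4$, also to be fixed later, and let $e\in\R^d$ be a unit vector. Put $\zeta:=\phi_{r^2}$ and $\vartheta:=\phi_\rho$. For small real $t$, the map $\Phi_t(x):=x+t\vartheta(x)e$ is a diffeomorphism which equals the identity outside $B'_{2\rho}$. Its Jacobian is $J_t:=1+t\partial_e\vartheta$.

Let $\X$ be the closed subspace of $\A^\sigma$ of functions vanishing outside $B'_{2\rho}$. By Lemma~\ref{wiener}(b),
$$v_t:=u\circ\Phi_t-u\qquad\text{(extended by zero)}$$
is a $C^\infty$ curve in $\X$. For $(t,v)\in\C\times\X$ we set
$$P:=(t\vartheta e,\,b+v),\qquad Q:=Q_0+(t\vartheta e,\,v),$$
$$V_w^+:=P(\cdot+w)-P,\qquad V_w^-:=P-P(\cdot-w),$$
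and we define
\begin{multline*}
\G(t,v):=\frac\zeta2\int_{\R^d}\Big[\K(Q,Z_w+V_w^+)\,J_t(\cdot+w)\\-\K(Q,Z_w+V_w^-)\,J_t(\cdot-w)\Big]dw-\zeta\tilde f(Q).
\end{multline*}

We claim that, for $r$ small, $\G$ is a holomorphic map into $\A$, bounded by $C_{r,\rho}$, on a ball of $\C\times\X$ of radius $1/C_{r,\rho}$. On such a ball, \eqref{small} gives $\|V_w^\pm\|<c_0|w|$ and $\|Q\|<c_0r/(2n)$. So Lemma~\ref{wiener}(d) controls $\tilde f(Q)$, and \eqref{KA} applies. The integrand is the sum of
$$\big[\K(Q,Z_w+V_w^+)-\K(Q,Z_w+V_w^-)\big]J_t(\cdot+w)$$
and
$$\K(Q,Z_w+V_w^-)\big[J_t(\cdot+w)-J_t(\cdot-w)\big].$$
Since $V_w^+-V_w^-=\delta P(\cdot,w)$, the first term has norm at most
$$C_\rho(2-\sigma)|w|^{-d-\sigma}\|\delta P(\cdot,w)\|,$$
whose integral is bounded by $C_\rho[P]_\sigma$. The second term, multiplied by $\zeta$, vanishes for $|w|\ge1$ and has norm at most $C_\rho(2-\sigma)|w|^{2-d-\sigma}$. Thus the integrals over $\{1/j<|w|<j\}$, multiplied by $\zeta$, are uniformly bounded holomorphic maps which converge pointwise. Their limit is holomorphic, and it may be differentiated under the integral sign. The claim follows.

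Next we check that
\begin{equation}\label{zero}
\G(t,v_t)=0\qquad\text{for small real }t .
\end{equation}
For $v=v_t$ we have $\tilde\Gamma(\Phi_t(y))=Z_y+P(y)$ for all $y$, and $Q=\tilde\Gamma\circ\Phi_t$ in $B'_{2r^2}$. We write \eqref{eq2} at the point $\bar x:=\Phi_t(x)$, substitute $y=\Phi_t(x+w)$, and symmetrize in $w$, using that $\K$ is odd. This gives \eqref{zero}, provided the principal value in \eqref{eq2} can be computed by removing $\Phi_t(B'_\eps(x))$ instead of $B'_\eps(\bar x)$.

To see that it can, note that near $\bar x$ the integrand in \eqref{eq2} is an odd function of $y-\bar x$ plus an integrable one. So we may remove the ellipsoid $\bar x+D\Phi_t(x)B'_\eps$. This differs from $\Phi_t(B'_\eps(x))$ by a set of measure $O(\eps^{d+1})$, on which the integrand is $O(\eps^{1-d-\sigma})$. The error is $O(\eps^{2-\sigma})$, and \eqref{zero} is proved.

\subsection{The linearized operator and conclusion}
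Let $T:=\partial_v\G(0,0)$. With $V_w^\pm$ computed at $(t,v)=(0,0)$, set
$$k_w^\pm:=\partial_{z_n}\K(Q_0,Z_w+V_w^\pm),\qquad k^0_w:=\partial_{z_n}\K(0,Z_w).$$
Then
$$Tv=\frac\zeta2\int_{\R^d}\Big[k_w^+\,\delta v(\cdot,w)+(k_w^+-k_w^-)\big(v-v(\cdot-w)\big)\Big]dw+gv,$$
where
$$g:=\frac\zeta2\int_{\R^d}\big[\partial_{x_n}\K(Q_0,Z_w+V_w^+)-\partial_{x_n}\K(Q_0,Z_w+V_w^-)\big]dw-\zeta\,\partial_{x_n}\tilde f(Q_0).$$
Arguing as above, $\|g\|\le C_r$. By \eqref{KA} and \eqref{small},
\begin{align*}
\|k_w^+-k^0_w\|&\le Cr(2-\sigma)|w|^{-d-\sigma},\\
\|k_w^+-k_w^-\|&\le C(2-\sigma)|w|^{-1-d-\sigma}\|\delta b(\cdot,w)\| .
\end{align*}

Let $T_0v:=\frac12\int k^0_w\,\delta v(\cdot,w)\,dw$. Lemma~\ref{wiener}(a) gives
$$\|Tv-\zeta T_0v\|\le Cr[v]_\sigma+C[b]_\sigma[v]_1+C_r\|v\|\le Cr[v]_\sigma+C_r\|v\| .$$
Here we used that $[b]_\sigma[v]_1\le Cr^{2-\sigma}\rho^{\sigma-1}[v]_\sigma\le Cr[v]_\sigma$, by Lemma~\ref{wiener}(c). Also, $\delta v(x,w)=0$ if $|x|\ge r^2$ and $|w|<r^2/2$, so that
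$$\|(1-\zeta)T_0v\|\le C_r\|v\| .$$

Finally, $-T_0$ is the Fourier multiplier $m(\xi)=\int k^0_w(1-\cos w\cdot\xi)\,dw$. The region $|w|\ge1/\Lambda$ contributes at most $C$ in absolute value. By \eqref{K2}, the region $|w|<1/\Lambda$ contributes a term with nonnegative real part. When $|\xi|\ge\Lambda$ this real part is at least $c|\xi|^\sigma$, as one sees by integrating over $|w|<1/|\xi|$. Hence $|m(\xi)|\ge c|\xi|^\sigma-C$, and $\|T_0v\|\ge c[v]_\sigma-C\|v\|$. Altogether,
$$\|Tv\|\ge(c-Cr)[v]_\sigma-C_r\|v\|\ge(c-Cr-C_r\rho)[v]_\sigma\qquad\text{for all }v\in\X,$$
again by Lemma~\ref{wiener}(c).

We fix first $r$ and then $\rho$, depending only on $d,L,\Lambda$, and obtain $\|v\|_\sigma\le C\|Tv\|$. Since $\partial_t^jv_t|_{t=0}=\vartheta^j\partial_e^ju$, Lemma~\ref{major} yields
$$|\partial_e^ju|\le C^jj!\quad\text{in }B'_\rho,\qquad\text{for all }j\ge1\text{ and }|e|=1 .$$
By polarization, mixed derivatives of order $j$ satisfy the same bound up to a factor $j^j/j!\le3^j$. This proves \eqref{an}.\qed

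\subsection{Proof of Corollary~\ref{linear}}
After a translation, a dilation and the subtraction of a constant, it suffices to prove analyticity near $0$ when $u(0)=0$ and $u\in C^\infty(\overline{B'_1})$. By Taylor expansion, $K$ extends holomorphically to the points $(x,w+w')$ with $w$ real, $|x|<c$ and $|w'|<c|w|$, and there it is $O(|w|^{-d-\sigma})$. Therefore
$$\K(X,Z):=[K(x,z)+K(x,-z)]\,z_n$$
satisfies \eqref{K1} and \eqref{K2} for $\Lambda$ large. The equation takes the form \eqref{eq}, with right hand side
$$f(X)-\int_{|y|>1}[K(x,y-x)+K(x,x-y)]\,(u(y)-x_n)\,dy,$$
which is holomorphic near $X=0$. Theorem~\ref{general} applies.\qed

\section{Proof of Theorem~\ref{main}}\label{s:main}

We show in turn that smooth solutions are analytic, that Lipschitz solutions are smooth, and that \eqref{crit} gives a Lipschitz bound.

One standard fact is used repeatedly. If $E$ contains a ball of radius $\varrho$ with $X$ on its boundary, then comparison with this ball shows that $H[E](X)$ exists in $(-\infty,+\infty]$ and that
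\begin{equation}\label{ball}
H_\eps[E](X)\ge H_r[E](X)-C_{n,s}\,r^{1-s}/\varrho\qquad\text{for }0<\eps<r .
\end{equation}
The symmetric statement holds for exterior balls.

\subsection{Smooth solutions are analytic}
We extend $k$ to complex arguments by $k(Z)=(\sum z_i^2)^{-(n+s)/2}$. If $Z$ is real and $|W|<|Z|/4$, then $\operatorname{Re}\sum(z_i+w_i)^2\ge\frac7{16}|Z|^2$. Hence
$$\K_s(Z):=z_n\int_0^1k(z,\theta z_n)\,d\theta$$
is odd and holomorphic in $\mathcal C$, with $|\K_s|\le C_{n,L}|Z|^{1-n-s}$ and $\partial_{z_n}\K_s=k$. For real $Z$ and $|z_n|\le a\le\infty$,
\begin{equation}\label{vert}
\int_{-a}^a\operatorname{sgn}(z_n-t)\,k(z,t)\,dt=2\K_s(Z).
\end{equation}

\begin{lemma}\label{smooth}
Let $E$ satisfy \eqref{graph} with $R=1$, where $u\in C^\infty(B'_1)$ satisfies \eqref{ub}. Assume that $H[E]=h$ on $\partial E\cap B_{1/4}$, with $h$ holomorphic and bounded by $\Lambda$ in $\{X\in\C^n:|X|<1/4\}$. Then \eqref{an} holds, with $C$ depending only on $n,L,\Lambda$.
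\end{lemma}

\begin{proof}
Let $\beta(Y):=\tc_E(Y)-\chi_{B'_1}(y)\operatorname{sgn}(u(y)-y_n)$. Then $|\beta|\le2$, and $\beta=0$ a.e.\ in $B_1$. So $\Psi(X):=\int\beta(Y)k(Y-X)\,dY$ is holomorphic for $|X|<1/4$, with
$$|\nabla\Psi|\le C_n\int_{|Y|>1}|Y|^{-n-1}\,dY\le C_n .$$
As in \cite[Section 3]{BFV}, we integrate along vertical lines using \eqref{vert}, and find
$$H[E](\Gamma(x))=2\,\PV\int_{B'_1}\K_s(\Gamma(y)-\Gamma(x))\,dy+\Psi(\Gamma(x)).$$
(Since $\partial E$ is smooth, it makes no difference whether balls or vertical cylinders are removed in the principal value.) This is \eqref{eq} with
$$\sigma=1+s,\qquad\K=(1-s)\K_s,\qquad f=(1-s)(h-\Psi)/2 .$$
The hypotheses of Theorem~\ref{general} hold after $\Lambda$ is enlarged in terms of $n$ and $L$.
\end{proof}

After a rigid motion and a dilation, Lemma~\ref{smooth} gives Corollary~\ref{cor}(i). Part (ii) follows, because the same statement with $C^\infty$ in place of analytic is known \cite{CRS,SV,CV,BFV}.

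\subsection{Lipschitz solutions are locally minimizing}
The next proof uses the calibration of \cite{Ca,Pag}. For global subgraphs, the minimality of viscosity solutions is proved in \cite{CL}.

\begin{lemma}\label{minim}
Let $E$ be a viscosity solution in $B_R$ satisfying \eqref{graph}, with $u$ Lipschitz near $0$. Then $\partial E$ is $s$-minimal in $B_\rho$ for some $\rho>0$.
\end{lemma}

\begin{proof}
After shrinking $R$ and rescaling, we may assume that $R=1$ and that $u$ is extended to a Lipschitz function on $\R^d$, with subgraph $S$. The function $\Psi(X):=\int(\tc_E-\tc_S)(Y)\,k(Y-X)\,dY$ is Lipschitz in $B_{1/2}$.

By \cite[Section 2]{CRS}, it is enough to prove that
\begin{equation}\label{sub}
I(A,E\setminus A)-I(A,E^c)\ge0\qquad\text{for all }A\subset E\cap B_\rho,
\end{equation}
together with the same property for $E^c$, which follows by symmetry. As $I(A,E^c)$ is finite, we may assume that $I(A,A^c)<\infty$.

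For small $\kappa>0$, the set $S_\kappa:=S+B_\kappa$ is the subgraph of a function $u_\kappa$ with $u\le u_\kappa\le u+C\kappa$. Let $X\in\partial S_\kappa\cap B_{1/4}$, and let $X_*$ be a nearest point of $\partial S$. Then $B_\kappa(X)$ is an exterior tangent ball for $S$ at $X_*$, and $S+X-X_*\subset S_\kappa$. Hence
$$H[S_\kappa](X)\ge H[S](X_*)\ge-\Psi(X_*)\ge-\Psi(X)-C\kappa .$$
Since $B_\kappa(X_*)\subset S_\kappa$, \eqref{ball} also gives $H_\eps[S_\kappa](X)\ge-C_\kappa$ for $\eps<1$.

Set $\omega_\kappa(X,Y):=\operatorname{sgn}\big(x_n-u_\kappa(x)-y_n+u_\kappa(y)\big)$, with $u_0:=u$. This function is antisymmetric, so for $\rho$ small
$$\int_A\int_{A^c\setminus B_\eps(X)}\omega_\kappa(X,Y)\,k(X-Y)\,dY\,dX=\int_AH_\eps[S_\kappa](x,u_\kappa(x))\,dX .$$
We let $\eps\to0$ and then $\kappa\to0$, using dominated convergence on the left and Fatou's lemma on the right. This gives
$$\int_A\int_{A^c}\omega_0(X,Y)\,k(X-Y)\,dY\,dX\ge-\int_A\Psi(\Gamma(x))\,dX .$$
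The left hand side of \eqref{sub} equals $\int_A\Psi+\int_A\int_{A^c}\tc_S(Y)k(X-Y)\,dY\,dX$. It is therefore at least
$$\int_A\Big[\Psi(X)-\Psi(\Gamma(x))+\int_{A^c}\big(\tc_S(Y)-\omega_0(X,Y)\big)k(X-Y)\,dY\Big]dX .$$

For $X\in A$ let $t:=u(x)-x_n\in(0,C\rho)$. Up to a null set, $\tc_S-\omega_0(X,\cdot)$ equals $2$ on $\{u(y)-t<y_n<u(y)\}$ and $0$ elsewhere. Keeping only the region $\rho<|y|<2\rho$, we see that the bracket is at least $-Ct+ct\rho^{-1-s}$. This is positive for $\rho$ small.
\end{proof}

\subsection{The Lipschitz bound}

\begin{lemma}\label{lip}
Let $E$ be a viscosity solution in $B_R$ satisfying \eqref{graph} and \eqref{crit}. Then $u$ is Lipschitz near $0$.
\end{lemma}

\begin{proof}
\emph{Step 1: a strictly monotone potential.} Let $\psi$ be smooth and nondecreasing, with $\psi=0$ on $[0,1]$ and $\psi=1$ on $[2,\infty)$. Set
$$k_j(Z):=\psi(j|Z|)\,k(Z),\qquad U_j(X):=\int_Ek_j(Y-X)\,dY .$$
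Take $\zeta\in C_c^\infty(B_R)$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_{R/2}$. For $j>8/R$,
$$-\partial_nU_j(0)=\int_E\partial_nk_j=\int_{B'_R}(\zeta k_j)(\Gamma(y))\,dy+\int_E\partial_n\big((1-\zeta)k\big).$$
By \eqref{crit}, this tends to $+\infty$ with $j$. We can thus fix $j>8/R$ and $r\in(0,R/8)$ such that
\begin{equation}\label{mono}
\partial_nU_j\le-1\quad\text{in }B_{4r}.
\end{equation}
We also fix $\eta\in C_c^\infty(B_r)$ with $0\le\eta\le1$ and $\eta=1$ in $B_{r/2}$. The constants below may depend on these choices, but not on the small parameter $\tau>0$.

\emph{Step 2: the contact points.} Let $E_\tau:=E-\tau e_n$ and
$$\lambda:=\inf\big\{|X-Y|/\eta^2(X):\ X\in\overline{E_\tau},\ \eta(X)>0,\ Y\in\overline{E^c}\big\}.$$
Since $u$ is continuous, $\overline{E_\tau}\cap\overline{B_r}$ has positive distance from $\overline{E^c}$. The pair $X=-\tau e_n$, $Y=0$ is admissible. So $0<\lambda\le\tau$, and the infimum is attained at some pair $(X_0,Y_0)$. Write
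$$\eta_0:=\eta(X_0)>0,\qquad Y_0=X_0+\lambda\eta_0^2\,e,\qquad q:=e+\lambda\nabla(\eta^2)(X_0),$$
where $|e|=1$. By the definition of $\lambda$,
\begin{equation}\label{incl}
B_{\lambda\eta^2(X)}(X)\subset E\qquad\text{for all }X\in\overline{E_\tau}\text{ with }\eta(X)>0 .
\end{equation}
In particular $E$ has an interior tangent ball at $Y_0$. The function $X\mapsto|X-Y_0|-\lambda\eta^2(X)$ is nonnegative on $\overline{E_\tau}$. It is smooth near $X_0$, and it vanishes at $X_0$ with gradient $-q\neq0$. So $E_\tau$ has an exterior tangent ball at $X_0$. Therefore
\begin{equation}\label{visc}
H[E](Y_0)\le0\le H[E_\tau](X_0).
\end{equation}

\emph{Step 3: a map that is conformal at $X_0$.} We have $|q-e|\le C\lambda\eta_0$. Choose a rotation $O$ with $Oq=|q|e$ and $|O-\mathrm{Id}|\le C\lambda\eta_0$, and write $|q|O=\mathrm{Id}+\lambda A$. Then
$$|A|\le C\eta_0,\qquad A^Te=\nabla(\eta^2)(X_0).$$
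Let $\Pi$ be the orthogonal projection onto $e^\perp$, and let $\theta\in C_c^\infty(B_1)$ equal $1$ near $0$. Define
$$W(X):=\theta\Big(\frac{X-X_0}{\eta_0}\Big)\frac{\Pi A(X-X_0)}{\eta_0^2},\qquad V:=\eta^2\,\frac{e+W}{|e+W|},\qquad\Phi:=\mathrm{Id}+\lambda V .$$
We have $|e+W|\ge1$ and $|D^iW|\le C\eta_0^{-i}$ for $i\le2$, while $\eta\le C\eta_0$ on the support of $W$. Hence $\|V\|_{C^2(\R^n)}\le C$. Moreover $DV(X_0)=ee^TA+\Pi A=A$.

Thus, for $\tau$ small, $\Phi$ is a diffeomorphism equal to the identity outside $B_r$, with
$$\Phi(X_0)=Y_0,\qquad D\Phi(X_0)=|q|O .$$
Let $G:=\Phi(E_\tau)$. Since $|V|=\eta^2$, \eqref{incl} and \eqref{graph} imply that
\begin{equation}\label{GE}
\chi_G\le\chi_E\quad\text{a.e.\ in }B_{R/2}.
\end{equation}

\emph{Step 4: comparison of the curvatures.} Put $Z:=X-X_0$. Because $D\Phi(X_0)$ is conformal and $|D\Phi(X)-D\Phi(X_0)|\le C\lambda\min\{|Z|,1\}$, we have
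$$\Big||q|^s\,k(\Phi(X)-Y_0)\det D\Phi(X)-k(Z)\Big|\le C\lambda\min\{|Z|,1\}\,k(Z).$$
The right hand side is integrable. Furthermore, $\Phi(B_\eps(X_0))$ and $B_{|q|\eps}(Y_0)$ differ only within an annulus of width $C\eps^2$ around $\partial B_{|q|\eps}(Y_0)$. A change of variables then gives
$$|q|^sH_{|q|\eps}[G](Y_0)\ge H_\eps[E_\tau](X_0)-C\lambda-C\eps^{1-s}.$$
Together with \eqref{visc}, this yields
$$\limsup_{\eps\to0}\int_{|Y-Y_0|>\eps}(\chi_E-\chi_G)(Y)\,k(Y-Y_0)\,dY\le C\lambda .$$
The function $k-k_j$ is nonnegative and vanishes outside $B_{R/4}$, and $|Y_0|<R/4$. By \eqref{GE} we may therefore replace $k$ by $k_j$, and obtain
\begin{align*}
U_j(Y_0)&\le\int_Gk_j(Y-Y_0)\,dY+C\lambda\\
&\le\int_{E_\tau}k_j(X-Y_0)\,dX+C\lambda=U_j(Y_0+\tau e_n)+C\lambda .
\end{align*}
The second inequality follows from the substitution $Y=\Phi(X)$, as $k_j$ is smooth. By \eqref{mono}, we conclude that $\tau\le C\lambda$.

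Now take $X=\Gamma(x)-\tau e_n$ in \eqref{incl}, with $x$ near $0$. We find that $u(y)>u(x)-\tau$ whenever $|y-x|<\tau/C$ and $\tau$ is small. This is the Lipschitz bound.
\end{proof}

\subsection{H\"older graphs and conclusion}
If $u$ is analytic near $0$, then $|u(y)|\le C|y|$ there, and \eqref{crit} holds. Conversely, assume \eqref{crit}. By Lemmata~\ref{lip} and~\ref{minim}, near $0$ the set $\partial E$ is a Lipschitz $s$-minimal surface. Such surfaces are $C^\infty$ by \cite[Theorem~1.1]{FV}. The Lipschitz bound excludes vertical tangent planes, so $u$ is $C^\infty$ near $0$. Lemma~\ref{smooth}, applied after a dilation, shows that $u$ is analytic near $0$.

It remains to prove the last assertion of Theorem~\ref{main}. We need a density estimate. It is \cite[Theorem 4.1]{CRS} for minimizers, and is due to Kwa\'snicki and Thompson \cite{KT} for viscosity solutions. We include a proof of the case we use.

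\begin{lemma}\label{dens}
If $E$ is a viscosity solution in $B_R$ satisfying \eqref{graph}, then $|E\cap B_r|\ge cr^n$ and $|B_r\setminus E|\ge cr^n$ for $0<r<R$, with $c=c(n,s)>0$.
\end{lemma}

\begin{proof}
Let $X\in B_{r/3}\setminus\overline E$ and $\varrho:=\dist(X,E)<r/3$, and let $X_*\in\partial E$ be a nearest point. For $\theta\in(0,1)$, the exterior version of \eqref{ball} gives
\begin{align*}
0\le H[E](X_*)&\le H_{\theta\varrho}[E](X_*)+C\varrho^{-s}\\
&\le-c(\theta\varrho)^{-s}+2(\theta\varrho)^{-n-s}|E\cap B_\varrho(X_*)|+C\varrho^{-s}.
\end{align*}
Fixing $\theta$ small, we get $|E\cap B_{2\varrho}(X)|\ge c\varrho^n$. The balls $B_{2\varrho}(X)$ lie in $B_r$, so Vitali's covering lemma gives $|B_{r/3}\setminus\overline E|\le C|E\cap B_r|$. As $|\partial E\cap B_R|=0$, the first estimate follows. The second is symmetric.
\end{proof}

Set $m(r):=|\{y\in B'_R:|\Gamma(y)|<r\}|$. If \eqref{crit} fails, then
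\begin{equation}\label{thin}
r^{-n-s}\,m(r)\le\int_{\{|\Gamma|<r\}}k(\Gamma(y))\,dy\longrightarrow0\qquad\text{as }r\to0 .
\end{equation}

Assume that $|u(x)-u(y)|\le M|x-y|^{1/(2+s)}$ near $0$. For $r$ small, let
$$l:=(r/M)^{2+s}\le r,\qquad T:=\{X\in B_r:\dist(X,\partial E)<l\}.$$
If $X\in T$, there is $y$ with $|X-\Gamma(y)|<l$. Then $|u(x)|\le|u(x)-u(y)|+|u(y)|\le3r$. Hence $|T|\le2r\,m(4r)$.

On the other hand, $\varphi:=\tc_E\min\{1,\dist(\cdot,\partial E)/l\}$ is Lipschitz with constant $1/l$, and it equals $\tc_E$ in $B_r\setminus T$. By Lemma~\ref{dens} and Poincar\'e's inequality,
$$cr^n\le\inf_{a\in\R}\int_{B_r}|\tc_E-a|\le|T|+Cr\int_{B_r}|\nabla\varphi|\le\frac{Cr}{l}\,|T| .$$
Thus $m(4r)\ge c\,l\,r^{n-2}=cM^{-2-s}r^{n+s}$. This is incompatible with \eqref{thin}, so \eqref{crit} holds. The proof of Theorem~\ref{main} is complete.\qed

\section{Proof of Theorem~\ref{cauchy}}\label{s:cauchy}

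We may assume $R=1$ and $L\ge1$. Let $r_0:=1/(8L)$. By Theorem~\ref{main}, $u$ is smooth in $B'_{2r_0}$. Set
$$q_u:=\sum_{j=2}^{d+3}|D^ju|^{1/(j-1)} .$$
By Lemma~\ref{smooth} and a dilation, it suffices to show that
\begin{equation}\label{apriori}
\max_{|x|\le r_0}\,(r_0-|x|)\,q_u(x)\le C(n,L).
\end{equation}

Suppose not. Then there are exponents $s_i\to\bar s\in[0,1]$ and corresponding solutions for which the maxima $N_i$ in \eqref{apriori} tend to infinity. We move to the origin the point of the graph where the maximum is attained, and dilate by the value of $q_u$ there. This produces solutions $E_i$ in $B_{6LN_i}$, which in that ball are subgraphs of $L$-Lipschitz functions $u_i$ with
$$u_i(0)=0,\qquad q_{u_i}(0)=1,\qquad q_{u_i}\le2\quad\text{in }B'_{N_i/2}.$$
Lemma~\ref{smooth} bounds each derivative of $u_i$ in $B'_{N_i/2-1}$, independently of $i$. So a subsequence converges in $C^\infty_{\rm loc}(\R^d)$ to a function $\bar u$ with bounded derivatives of every positive order and $q_{\bar u}(0)=1$. We reach a contradiction by showing that $\bar u$ is affine.

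Let $\rho:=N_i/4$ and $\mathcal T:=B'_\rho\times(-L\rho,L\rho)$, and drop the index $i$. By \eqref{vert}, for $|x|<N_i/8$ the equation reads
\begin{equation}\label{cyl}
\int_{B'_\rho}\big[\K_s(w,u(x+w)-u(x))-\K_s(w,u(x)-u(x-w))\big]dw=-\Theta(\Gamma(x)),
\end{equation}
where $\Theta(X):=\int_{\mathcal T^c}\tc_E(X+Z)k(Z)\,dZ$. We have $|\Theta|\le C\rho^{-s}/s$. The Lipschitz constant of $\Theta$ is at most the total variation of $k\chi_{\mathcal T^c}$, hence at most $C\rho^{-1-s}$. Here $C=C(n,L)$.

\emph{Case $\bar s<1$.} We differentiate \eqref{cyl} in a direction $e$. The new integrand is bounded by $C\min\{|w|^2,1\}|w|^{-n-s}$, so we can pass to the limit. The bounded smooth function $v:=\partial_e\bar u$ then satisfies
$$\PV\int_{\R^d}\frac{v(y)-v(x)}{\big(|x-y|^2+|\bar u(x)-\bar u(y)|^2\big)^{(n+\bar s)/2}}\,dy=0\qquad\text{in }\R^d .$$
The kernel is symmetric and comparable to $|x-y|^{-d-\sigma}$, with $\sigma=1+\bar s\in[1,2)$, and $v$ is also a weak solution. For such kernels, the H\"older estimate of \cite{Kas,Co} provides $\beta>0$ and $C$ such that
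$$[v]_{C^{0,\beta}(B'_r)}\le Cr^{-\beta}\|v\|_{L^\infty(\R^d)}\qquad\text{for all }r>0 .$$
Hence $v$ is constant.

\emph{Case $\bar s=1$.} The integrand in \eqref{cyl} is $O(|w|^{-d-s})$ for $|w|\ge1$. For $|w|\le1$ it equals
$$k(w,\nabla u(x)\cdot w)\,D^2u(x)w\cdot w+O(|w|^{3-n-s}).$$
We multiply \eqref{cyl} by $1-s$ and pass to the limit. With $g:=\mathrm{Id}+\nabla\bar u\otimes\nabla\bar u$, this gives
$$\int_{S^{d-1}}\frac{D^2\bar u\,\theta\cdot\theta}{(g\theta\cdot\theta)^{(d+2)/2}}\,d\theta=0 .$$
Computing $\int_{\R^d}w\otimes w\,e^{-gw\cdot w}\,dw$ in polar coordinates shows that the left hand side is a positive multiple of $\operatorname{tr}(g^{-1}D^2\bar u)$. So $\bar u$ is an entire solution of the classical minimal surface equation with bounded gradient. It is affine by Moser's theorem \cite{Mo}.\qed

\section{Proof of Theorem~\ref{sharp}}\label{s:sharp}

\subsection{An example with a vertical tangent}
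We first work in the plane, with coordinates $(x,y)$, so that $d=1$ and $k(Z)=|Z|^{-2-s}$. Let $\sigma:=1+s$. For small functions $g$ and $\psi$, consider
$$F:=\{\psi(x)-1<y<g(x)\}\cup\{y>\psi(x)+1\}.$$
We will use the two outer sheets of $\partial F$ to bend the middle one. Since
$$\tc_F=\tc_{\{y<g\}}-\tc_{\{y<\psi+1\}}-\tc_{\{y<\psi-1\}}\quad\text{a.e.},$$
formula \eqref{vert} gives $H[F](x,g(x))=2\mathcal N(g,\psi)(x)$, where
\begin{align*}
\mathcal N(g,\psi):={}&\frac12\int_\R\delta g(\cdot,w)\int_0^1k\big(w,\ g-g(\cdot-w)+\theta\,\delta g(\cdot,w)\big)\,d\theta\,dw\\
&-\int_\R\big(\psi(\cdot+w)-g\big)\int_{-1}^1k\big(w,\ 1+\theta(\psi(\cdot+w)-g)\big)\,d\theta\,dw .
\end{align*}
As in Lemma~\ref{wiener}(a),
$$\|g(\cdot+w)-g\|_2\le|w|\,\|g\|_3,\qquad\int_\R\|\delta g(\cdot,w)\|_2\,|w|^{-1-\sigma}\,dw\le C\|g\|_{2+\sigma}.$$
By Lemma~\ref{wiener}(d), $\mathcal N$ is therefore analytic from a neighborhood of $0$ in $\A^{2+\sigma}\times\A^2$ to $\A^2$, and $\mathcal N(0,0)=0$. We restrict it to real, odd, $2\pi/N$-periodic functions. It preserves this class: if $g$ and $\psi$ are odd, then $-F=F^c$ up to a null set.

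Let $p(w):=(1+w^2)^{-(2+s)/2}$. Its Fourier transform $\hat p$ is positive, since $p$ is a superposition of Gaussians. The derivatives $\partial_g\mathcal N(0,0)$ and $\partial_\psi\mathcal N(0,0)$ are the Fourier multipliers
$$2\hat p(0)-c_s|\xi|^\sigma\quad(c_s>0)\qquad\text{and}\qquad-2\hat p(\xi).$$
The first is an isomorphism on our class if $N$ is large, and we fix such an $N$. As the second never vanishes, there are odd trigonometric polynomials $\psi_1,\psi_2$ for which the linearized equation has the solutions $(\sin^3Nx,\psi_1)$ and $(\sin Nx,\psi_2)$.

The implicit function theorem now gives a smooth family of solutions of $\mathcal N(g_{a,b},a\psi_1+b\psi_2)=0$, with
$$g_{a,b}=a\sin^3Nx+b\sin Nx+O(a^2+b^2)\qquad\text{in }\A^{2+\sigma}\subset C^3 .$$
By the same theorem, there is $b=b(a)=O(a^2)$ such that $g:=g_{a,b(a)}$ has $g'(0)=0$. Also $g(0)=g''(0)=0$ by oddness, and $g'''(0)=6N^3a+O(a^2)>0$ for small $a>0$. Thus $g'(x)$ is comparable to $x^2$ near $0$. The local inverse $g^{-1}$ is then of class $C^{0,1/3}$, and it is not Lipschitz at $0$.

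Let $E:=F\times\R^{n-2}$. Integration in the last $n-2$ variables shows that $H[E]$ is a constant multiple of $H[F]$. So $E$ is a viscosity solution near $0$, where its boundary is a $C^3$ graph. By Lemma~\ref{minim}, $\partial E$ is $s$-minimal in a small ball. In coordinates with $x_1=y$ and $x_n=-x$, it satisfies \eqref{graph} with $u=-g^{-1}(x_1)$. This proves (i).

\subsection{The case of flat cones}
If \eqref{crit} holds, (ii) follows from Theorem~\ref{main}. Otherwise \eqref{thin} holds. Then, for every $\varphi\in C_c^\infty(B_\rho)$,
$$\Big|\int_{E/r}\partial_n\varphi\Big|=r^{-d}\,\Big|\int\varphi(\Gamma(y)/r)\,dy\Big|\le C_\varphi\,r^{-d}\,m(\rho r)\longrightarrow0\qquad\text{as }r\to0 .$$
So every blow-up of $E$ at $0$ has the form $E'\times\R$. Blow-ups are nontrivial $s$-minimal cones, and $E'\times\R$ is minimizing only if $E'$ is \cite[Theorems 4.1, 9.2 and 10.1]{CRS}. By assumption, $E'$ is a half-space.

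The density estimates, \cite[Theorem 6.1]{CRS} and \cite{BFV} now show that $\partial E$ is a smooth hypersurface near $0$, with vertical tangent plane at $0$. It is analytic by Corollary~\ref{cor}(i).

After a rotation of $\R^d$, we can write it as $x_1=g(x_2,\dots,x_n)$ with $g(0)=0$ and $\nabla g(0)=0$. The function $\gamma(t):=g(0,\dots,0,t)$ satisfies $u(\gamma(t)e_1)=t$, so it is injective near $0$. As $\gamma'(0)=0$, this forces $\gamma''(0)=0$, and hence $|\gamma(t)|\le C|t|^3$. It follows that $|u(x)|\ge c|x|^{1/3}$ at the points $x=\gamma(t)e_1$. Therefore \eqref{crit} cannot fail when $u(x)=o(|x|^{1/3})$, and (ii) is proved.\qed

\end{document}
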